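# Mean curvature flow and the incompressible Ball–Evans problem in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an area-preserving $W^{1,p}$ homeomorphism of a bounded planar Lipschitz domain is a strong $W^{1,p}$ limit of smooth area-preserving diffeomorphisms, for every $1\le p<\infty$. Smooth boundary values can be kept, and the result holds locally on every open set. For $p<2$, "area-preserving" cannot be weakened to "Jacobian one almost everywhere". The approximations come from a Lagrangian mean curvature flow, which we start from the graph of an arbitrary area-preserving homeomorphism.

## 1. Introduction

The Ball–Evans problem asks whether Sobolev homeomorphisms can be approximated in norm by diffeomorphisms. Its incompressible version, attributed to A. Azevedo, is Open Problem 5 in Hencl's survey [H]:

> If $f\in W^{1,p}$ is a homeomorphism with $J_f:=\det Df=1$ a.e., can it be approximated in $W^{1,p}$ by diffeomorphisms with Jacobian one?

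Hencl notes that this is open already in the plane.

**Previous results.** Without the constraint, the planar problem was solved by Iwaniec, Kovalev and Onninen [IKO] for $p>1$ and by Hencl and Pratelli [HP] for $p=1$. A solution in dimension three was recently announced [OAI]. Simultaneous approximation of a planar map and its inverse was obtained for $p=1$ by Pratelli [P], and for bi-Lipschitz maps, with a loss in the constant, by Daneri and Pratelli [DP]. These theorems do not preserve the condition $J=1$. With the constraint, uniform approximation is known (Oh [Oh], Sikorav [S]). I know of no earlier result in a Sobolev norm, even for general bi-Lipschitz maps.

**Results.** A homeomorphism is *area-preserving* if it preserves orientation and Lebesgue measure. For a planar homeomorphism in $W^{1,1}_{loc}$, this is equivalent to $J_f=1$ a.e. together with Lusin's condition (N), which says that null sets have null images. Condition (N) is automatic for homeomorphisms in $W^{1,2}_{loc}$. See [HK] for these facts.

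A *smooth incompressible embedding* of a compact set $K$ is a $C^\infty$ diffeomorphism defined near $K$ with Jacobian one on $K$.

**Theorem 1.** Let $1\le p<\infty$, let $\Omega\subset\mathbb R^2$ be open, and let $f\in W^{1,p}_{loc}(\Omega,\mathbb R^2)$ be a homeomorphism onto its image with $J_f=1$ a.e. If $p<2$, assume (N).

(a) For every open $V\Subset\Omega$, there are smooth incompressible embeddings $f_k$ of $\overline V$ with $f_k\to f$ uniformly and in $W^{1,p}(V)$, and $f_k^{-1}\to f^{-1}$ in $W^{1,p}_{loc}(f(V))$.

(b) If $\Omega$ is a bounded Lipschitz domain and $f\in W^{1,p}(\Omega)$, there are smooth incompressible embeddings $f_k$ of $\overline\Omega$ with $f_k\to f$ in $W^{1,p}(\Omega)$.

(c) In (b), suppose that $f$ extends to a homeomorphism $\overline\Omega\to f_0(\overline\Omega)$ equal to $f_0$ on $\partial\Omega$, where $f_0$ is a smooth incompressible embedding of $\overline\Omega$. Then one can take $f_k=f_0$ near $\partial\Omega$, with $f_k\to f$ and $f_k^{-1}\to f^{-1}$ both uniformly and in $W^{1,p}$.

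In particular, let $\mathcal W$ be continuous on $SL(2,\mathbb R)$ with $|\mathcal W(B)|\le C(1+|B|^p)$. Then $\int_\Omega\mathcal W(Df)$ has no Lavrentiev gap between the maps in (c) and the smooth ones.

**Theorem 2.** Condition (N) is necessary for Theorem 1(a). Moreover, there is a homeomorphism of a square that lies in $W^{1,p}$ for all $p<2$, has $J_f=1$ a.e., and fails (N).

So on planar Lipschitz domains the answer to the question is yes for $p\ge2$. For $p<2$ it is yes exactly for the maps satisfying (N). We do not treat higher dimensions, the preservation of rough boundary values, or convergence up to a non-Lipschitz boundary.

Theorem 1 comes from the graphical mean curvature flow
$$\partial_tu=g^{ij}\partial_{ij}u,\qquad g=I+Du^TDu,\qquad u(\cdot,t):\mathbb R^2\to\mathbb R^2. \tag{1}$$
For $0<\kappa\le1$, let $\mathcal P_\kappa$ be the set of continuous maps with $u(x+m)=u(x)+\kappa m$ for all $m\in\mathbb Z^2$. We write $|\cdot|$ for the Euclidean norm of a matrix and $\|\cdot\|$ for its operator norm.

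**Theorem 3.** Let $F\in\mathcal P_1$ be an area-preserving homeomorphism. There is a smooth solution $F_t\in\mathcal P_1$, $0<t<1$, of (1), consisting of area-preserving diffeomorphisms, such that $F_t\to F$ uniformly as $t\to0$. Moreover:

1. If $F\in W^{1,p}_{loc}(V)$, with $V$ open and $1\le p<\infty$, then $F_t\to F$ in $W^{1,p}_{loc}(V)$.
2. If $F$ is $L$-bi-Lipschitz, then so is every $F_t$.
3. If $F=\mathrm{id}$ on an open set $V$, then $F_t\to\mathrm{id}$ in $C^1_{loc}(V)$.

For smooth $F$ this flow was constructed by Wang [W1]. Earlier results for Lipschitz graphs in higher codimension assume a small slope [KL], or a Lagrangian potential with restricted Hessian [CCH, CCY].

**Method.** We use the idea of Chau, Chen and He [CCH]. A pointwise condition preserved by the flow, combined with a blow-up argument and a Bernstein theorem, gives estimates independent of the initial curvature. The flow can then be started from rough data.

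Their condition is convex, so their data can be mollified. The condition $J=1$ is not convex. We relax it to $|J|<1$, give up injectivity, and construct approximations in this larger class by hand (§§3–4). The limit of their flows has $|J|\le1$ and degree one. This forces $J\equiv1$, which also restores injectivity.

## 2. Estimates for the flow

We use two known facts. First, if $u_0\in\mathcal P_\kappa$ is smooth and $|J_{u_0}|<1$, then (1) has a smooth solution in $\mathcal P_\kappa$ for all $t\ge0$, and $|J|<1$ persists. This is the long-time existence theorem for area-decreasing maps between flat tori ([TW, Theorem A and the remark following it]; see also [STW]).

Second, let $\Sigma_t$ be the graph of $u(\cdot,t)$. Its area element is $d\mu=W\,dx$, where $W=\sqrt{1+|Du|^2+J^2}$. Put $\eta=1/W$ and $\mathcal H=\frac d{dt}-\Delta_{\Sigma_t}$, with the time derivative taken along the normal motion. Let $\lambda_1,\lambda_2$ be the singular values of $Du$, and let $a_{ij},b_{ij}$ be the components of the second fundamental form $A$ in the associated frames. Wang's formulas ([W2, §3], [TW, §3]) give
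$$\mathcal H\eta=\eta\Big(|A|^2-2\lambda_1\lambda_2\sum_k(a_{1k}b_{2k}-a_{2k}b_{1k})\Big),$$
$$\mathcal H\log\eta\ge|A|^2+2\lambda_1\lambda_2(a_{12}b_{11}+a_{22}b_{12}).$$
Off-diagonal entries occur twice in $|A|^2$, and $2|xy|\le(2x^2+y^2)/\sqrt2$. So when $|J|\le1$,
$$\mathcal H\eta\ge0,\qquad \mathcal H\log W\le-\tfrac14|A|^2. \tag{2}$$

For a solution in $\mathcal P_\kappa$ that is continuous up to $t=0$, the maximum principle shows that $\sup|u-\kappa\,\mathrm{id}|$ does not increase. Since $0<g^{-1}\le I$, it also gives, for any affine map $\ell$ and any $B>0$,
$$|u_0-\ell|\le\delta+B|x-x_0|^2\ \text{ on }\mathbb R^2\quad\Longrightarrow\quad|u(x_0,t)-\ell(x_0)|\le\delta+4Bt. \tag{3}$$
Indeed, compare $e\cdot(u-\ell)$ with $\delta+B(|x-x_0|^2+4t)$ for each unit vector $e$.

The next lemma adapts the scalar two-point method of Kruzhkov and Andrews–Clutterbuck [AC]. A different gradient estimate for area-decreasing flows, which we do not use, appears in [Wan].

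**Lemma 4 (gradient).** Let $u\in\mathcal P_\kappa$ be a smooth solution for $t\ge0$ with $|J|\le1$, and let $M\ge1+2\sup|u_0-\kappa\,\mathrm{id}|$. Suppose $\delta,\rho\in(0,1]$ and $|u_0(x)-u_0(x')|\le\delta$ whenever $|x-x'|\le\rho$. Then
$$\|Du(\cdot,8M\delta)\|\le\frac{8M^2}{\rho\delta}.$$

*Proof.* For $0<r=|x-x'|\le1$ and $0\le t\le8M\delta$, set
$$d=|u(x,t)-u(x',t)|\le M,\qquad a=\frac t{4M}-\delta,\qquad \Xi=\frac{(d+a)_+^2-a_+^2}{r}.$$
At the final time $\Xi\ge2\delta d/r$. So it suffices to show that $K:=\sup\Xi\le16M^2/\rho$. Suppose not.

*The supremum is attained.* As $r\to0$ near a point $(x_0,t_0)$, the upper limit of $\Xi$ is at most $2a_+\|Du(x_0,t_0)\|$. If this number is positive, take the points $x_0\pm r\xi/2$ with $\xi$ a direction of maximal stretch. They give $\Xi=2a\|Du\|+\|Du\|^2r+O(r^2)$, which is strictly larger. By periodicity, $K$ is therefore attained with $r>0$.

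We have $\Xi\le M^2/\rho$ at $t=0$ and $\Xi\le3M^2$ at $r=1$. So the maximum has $t>0$ and $r<1$.

Put $S=\sqrt{Kr+a_+^2}$ and $\omega(r,t)=S-a$. Then $d-\omega\le0$, and at the maximum point $d=\omega>0$. At that point $\omega\le M$ and $S\le2M$. With $P=\omega_r=K/(2S)\ge4$, we have
$$\omega_{rr}=-\frac{P^2}S,\qquad \omega_t\ge-\frac1{4M},\qquad 0\le\frac1{Pr}-\frac1\omega\le\frac2S. \tag{4}$$
The last difference equals $1/(S+a)$ if $a>0$, and $2/S-1/(S-a)$ otherwise.

*Frames.* Rotate the source and the target so that $x-x'=re_1$ and $u(x)-u(x')=\omega e_1$. The first-order conditions give
$$Du(x)=\begin{pmatrix}P&0\\ b&q\end{pmatrix},\qquad |q|\le1/P,$$
and the same form at $x'$, where we use primes. Define
$$N=1+P^2+b^2,\quad m=\frac{1+P^2}N,\quad \alpha=(1+mq^2)^{-1/2},\quad\beta=\alpha qm,\quad\gamma=\alpha q\sqrt m.$$
The vectors $\tau=e_1/\sqrt N$ and $\sigma=\alpha(e_2-bqN^{-1}e_1)$ are $g$-orthonormal. The second component $u^2$ of $u$ satisfies $(Du^2\tau)^2=1-m$ and $Du^2\sigma=\beta$.

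For any vectors $\xi,\xi'$, the second-order condition is
$$\begin{aligned}D^2u^1(x)(\xi,\xi)-D^2u^1(x')(\xi',\xi')\le{}&\omega_{rr}(\xi_1-\xi_1')^2+\frac Pr(\xi_2-\xi_2')^2\\&-\frac1\omega\big(Du^2(x)\xi-Du^2(x')\xi'\big)^2.\end{aligned}$$
Sum this over the pairs $(\tau,0)$, $(0,\tau')$, $(\sigma,\sigma')$, and use (1) and $\partial_t(d-\omega)\ge0$. With $s=2-m-m'\in[0,2]$, we obtain
$$\omega_t\le-\frac{2-s}S\,\frac{P^2}{1+P^2}-\frac s\omega+\frac Pr(\alpha-\alpha')^2-\frac{(\beta-\beta')^2}\omega. \tag{5}$$

*The last two terms.* We can write $(\alpha,\gamma)=(\cos\vartheta,\sin\vartheta)$ with $|\vartheta|\le\arctan(1/P)$. Hence $|\alpha-\alpha'|\le|\gamma-\gamma'|/P$. Also $|\beta|\le|\gamma|\le1/P$ and $|\gamma-\beta|\le(1-m)/P$, so
$$(\gamma-\gamma')^2-(\beta-\beta')^2\le4s/P^2.$$
By (4), the last two terms of (5) total at most
$$\Big(\frac1{Pr}-\frac1\omega\Big)(\gamma-\gamma')^2+\frac{4s}{P^2\omega}\le\frac8{P^2S}+\frac s{4\omega}.$$
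Finally, $8/(P^2S)=32S/K^2\le1/(4M)$. Therefore
$$-\frac1{4M}\le\omega_t\le-\frac34\Big(\frac{2-s}S+\frac s\omega\Big)+\frac1{4M}\le-\frac1{2M},$$
a contradiction. ∎

The next proof combines the blow-up scheme of [CCH] with Wang's use of the monotonicity formula [W2].

**Lemma 5 (curvature).** If $u$ is a smooth solution on $\overline B_r\times[-r^2,0]$ with $|Du|\le L$ and $|J|\le1$, then $|D^ku(0,0)|\le C(k,L)r^{1-k}$ for all $k\ge2$.

*Proof.* Bounds on $Du$ and $D^2u$ bound $\partial_tu$. By interpolation they then bound the parabolic Hölder norm of $g^{ij}$, and Schauder theory gives interior bounds on all higher derivatives. So it suffices to treat $k=2$ and $r=1$.

If the estimate fails along a sequence $u_j$, choose points maximizing $\min(1-|x|,\sqrt{1+t})\,|D^2u_j|$. Rescale parabolically by $|D^2u_j|$ at these points. A subsequence converges to a solution on $\mathbb R^2\times(-\infty,0]$ with
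$$u(0,0)=0,\quad|Du|\le L,\quad|J|\le1,\quad|D^2u|\le2,\quad|D^2u(0,0)|=1.$$

Let $\varrho=(4\pi|t|)^{-1}e^{-|X|^2/4|t|}$ for $X\in\mathbb R^4$. By Huisken's monotonicity formula (see [EH] for entire graphs and weights), $\Theta(t)=\int\varrho\,d\mu$ is nonincreasing. It tends to $1$ as $t\uparrow0$. The weighted formula and (2) give
$$\frac d{dt}\int\varrho\log W\,d\mu\le-\frac14\int|A|^2\varrho\,d\mu.$$
The integral being differentiated is bounded. So there are $t_j\to-\infty$ with $|t_j|\int_{\Sigma_{t_j}}|A|^2\varrho\,d\mu\to0$.

Write $|t_j|^{-1/2}\Sigma_{t_j}$ as the graph of $v_j$. The maps $v_j$ are uniformly Lipschitz, and $v_j(0)$ is bounded because $\Theta\ge1$. Also $D^2v_j\to0$ in $L^2_{loc}$. So a subsequence converges locally uniformly and in $W^{1,2}_{loc}$ to an affine map, which gives $\lim\Theta(t_j)\le1$.

Thus $\Theta\equiv1$, and equality in the monotonicity formula gives $\Sigma_t=\sqrt{-t}\,\Sigma_{-1}$. Since the curvature stays bounded as $t\uparrow0$, it vanishes. This contradicts $|D^2u(0,0)|=1$. ∎

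**Lemma 6 (energy).** Let $u\in\mathcal P_\kappa$ be a smooth solution with $|J|\le1$. Let $\Phi:\mathbb R\to\mathbb R$ be convex and zero on $(-\infty,0]$, and let $\phi=1-(|x-x_0|^2+4t)/R^2$. Then $\int_{\mathbb R^2}\Phi(\phi W)\,dx$ is nonincreasing in $t$.

*Proof.* By approximation we may assume that $\Phi$ is smooth. The function $G(\phi,\eta)=\eta\,\Phi(\phi/\eta)\ge0$ is jointly convex, nondecreasing in $\phi$, and nonincreasing in $\eta$. Since $\mathcal H\phi\le0$ and $\mathcal H\eta\ge0$, we get $\mathcal HG\le0$. Hence, with $H$ the mean curvature vector,
$$\frac d{dt}\int G\,d\mu\le\int(\Delta G-|H|^2G)\,d\mu\le0.$$
Finally, $G\,d\mu=\Phi(\phi W)\,dx$. ∎

## 3. Filling a polygon without increasing area

**Lemma 7.** Let $\Pi$ be a closed simple polygon and $R$ a rectangle with $|R|>|\Pi|$. Every Lipschitz monotone parametrization $\partial R\to\partial\Pi$ has a Lipschitz extension $w:R\to\Pi$ with
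$$|J_w|\le1\ \text{ a.e.},\qquad\int_R|Dw|\le C\operatorname{per}(\Pi)\operatorname{per}(R),$$
where $C$ is an absolute constant.

*Proof.* Let $c$ be a closed polygonal path in $\Pi$, of length $|c|$. A *trace* of $c$ is a Lipschitz map on $\partial R$ that traverses $c$ once monotonically, with pauses allowed. Say that $c$ has *type* $(a,E)$ if, for every rectangle $R$ with $|R|>a$, every trace has a Lipschitz extension into $\Pi$ with $|J|\le1$ and $\int_R|Dw|\le E\operatorname{per}(R)$. A bar denotes a reversed path.

*Step 1: changing the trace.* It suffices to extend one trace on each rectangle, at the cost of adding $C|c|$ to $E$.

To see this, fill a slightly smaller homothetic rectangle. Write the inner and outer traces as $c\circ s_0$ and $c\circ s_1$. Here $c$ is parametrized periodically by arclength, and $s_0,s_1$ are monotone lifts with $|s_0-s_1|\le2|c|$. In the collar use $c\circ((1-\tau)s_0+\tau s_1)$, where $\tau\in[0,1]$ is the radial parameter. This map has zero Jacobian.

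If $R$ is the unit square, the collar contributes at most $C|c|$ to $\int|Dw|$, however thin it is. Passing affinely to a general $R$ multiplies this bound by at most $\operatorname{per}(R)$.

*Step 2: splitting.* Let $c=\alpha\beta$, and let $\sigma$ be a path with the same endpoints as $\alpha$. Suppose $\alpha\bar\sigma$ and $\sigma\beta$ have types $(a_1,E_1)$ and $(a_2,E_2)$.

If $|R|>a_1+a_2$, cut $R$ perpendicular to its longer side into $R_1,R_2$ with $|R_i|>a_i$. Map the cut to $\sigma$ and fill both pieces. We have $\operatorname{per}R_i\le\operatorname{per}R$ and $\operatorname{per}R_1+\operatorname{per}R_2\le\frac32\operatorname{per}R$. Hence $c$ has type
$$\Big(a_1+a_2,\ \max(E_1,E_2)+\tfrac12\min(E_1,E_2)+C|c|\Big). \tag{6}$$

*Step 3: elementary loops.* A loop $\alpha\bar\alpha$ has type $(0,C|\alpha|)$: use a map depending on one coordinate only.

Next, suppose that in some orthonormal coordinates $c$ bounds a polygon $\{x_0\le x\le x_1,\ h_-(x)\le y\le h_+(x)\}$ of area $a$, with $h_\pm$ continuous and piecewise linear. Put $h=h_+-h_-$. On $R=[0,l_1]\times[0,l_2]$ define
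$$w(\xi,\zeta)=\Big(X,\ h_-(X)+\frac\zeta{l_2}h(X)\Big),\qquad \int_{x_0}^{X(\xi)}(h+\varepsilon)=\frac\xi{l_1}\int_{x_0}^{x_1}(h+\varepsilon).$$
This map is Lipschitz. If $|R|>a$ and $\varepsilon>0$ is small, then $0\le J_w\le(a+\varepsilon(x_1-x_0))/|R|\le1$. Also $\int|\partial_\xi w|\le l_2|c|$ and $\int|\partial_\zeta w|\le l_1|c|$. So $c$ has type $(a,C|c|)$.

*Step 4: geodesic triangles.* We use the standard structure of shortest paths in a simple polygon [CEG]. A geodesic triangle consists of three doubly traversed tails, possibly trivial, attached to a *core*. The core is either a point or a simple polygon with exactly three convex vertices. Shortest paths whose boundary endpoints do not interlace do not cross. The triangles of a geodesic triangulation formed by such paths have cores with disjoint interiors.

In a nondegenerate core, the three convex turning angles sum to less than $3\pi$. The signed total turning is $2\pi$, so the total absolute turning is less than $4\pi$. Averaged over unit vectors $e$, the number of local extrema of $x\cdot e$ along the boundary equals the total absolute turning divided by $\pi$. For generic $e$ this number is even, so for some generic $e$ it equals $2$.

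The core therefore has the form in Step 3. Splitting off the tails by Step 2, with $\sigma$ constant, shows that a geodesic triangle $T$ has type $(\text{area of its core},\,C|T|)$.

*Step 5: induction.* Bisect $\partial\Pi$ repeatedly by arclength, stopping at arcs that contain at most one vertex of $\Pi$. For each arc $I$, let $\sigma_I$ be the shortest path joining its endpoints, so that $|\sigma_I|\le|I|$. Let $c_I=I\bar\sigma_I$.

If $I$ is terminal, $c_I$ is itself a geodesic triangle. Otherwise $I$ has halves $I',I''$, and two splittings decompose $c_I$ into $c_{I'}$, $c_{I''}$ and the triangle $\sigma_{I'}\sigma_{I''}\bar\sigma_I$.

Let $a_I$ be the total area of the cores arising from $I$ and its descendants. We claim that $c_I$ has type $(a_I,C_*|I|)$ for a large absolute constant $C_*$. Step 4 proves this for terminal arcs. If it holds for $I'$ and $I''$, then (6) gives $c_I$ the constant
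$$\tfrac32\cdot C_*\frac{|I|}2+C|I|\le C_*|I|.$$
Now take $I=\partial\Pi$. Then $\sigma_I$ is constant and $a_I\le|\Pi|$. ∎

## 4. Area-decreasing approximations

We first smooth Lipschitz maps while keeping an upper bound on the Jacobian. The device of stretching a set of small measure is known; compare [FK], which builds on work of Alberti, Csörnyei and Preiss.

**Lemma 8.** Let $w\in\mathcal P_1$ be Lipschitz with $|J_w|\le\lambda$ a.e., where $\lambda\ge1$. There are smooth $w_j\in\mathcal P_1$ with $|J_{w_j}|\le\lambda+o(1)$ that converge to $w$ uniformly and in $W^{1,1}_{loc}$.

*Proof.* Let $L$ be the Lipschitz constant of $w$, and let $v_j$ be mollifications converging to $w$. For suitable $\varepsilon_j\to0$, the compact sets $E_j=\{x\in[0,1]^2:|J_{v_j}|\ge\lambda+\varepsilon_j\}$ have measure tending to zero. Choose smooth $\varrho_j>0$ on $\overline B_4$ with $\varrho_j\ge L^2$ on $E_j$ and $\int\varrho_j\to0$.

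By [CNS], there is a smooth convex $h_j$ with $\det D^2h_j=\varrho_j$ in $B_4$ and $h_j=0$ on $\partial B_4$. Alexandrov's estimate gives $\sup|h_j|\le C(\int\varrho_j)^{1/2}$. By convexity, $h_j\to0$ in $C^1(B_3)$.

Fix a nonnegative $\chi\in C_c^\infty(B_3)$ equal to $1$ near $[0,1]^2$, and set $H_j=\sum_{m\in\mathbb Z^2}(\chi h_j)(\cdot+m)$. On $[0,1]^2$ we have $D^2H_j\ge D^2h_j-o(1)I$. So $\mathrm{id}+\nabla H_j\in\mathcal P_1$ is a diffeomorphism, with Jacobian at least $1-o(1)$ everywhere and at least $L^2$ on $E_j$. Let $\psi_j$ be its inverse and put $w_j=v_j\circ\psi_j$. The Jacobian bound and the uniform convergence follow.

The matrices $D\psi_j$ are symmetric, satisfy $0<D\psi_j\le(1+o(1))I$, and have mean $I$. Hence $D\psi_j\to I$ in $L^1$ on the torus. In particular, $|\psi_j^{-1}(N)|\le2|N|+o(1)$ uniformly over measurable subsets $N$ of the torus. The theorems of Lusin and Egorov now give $Dv_j\circ\psi_j\to Dw$ in measure. Bounded convergence finishes the proof. ∎

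**Proposition 9.** Let $F\in\mathcal P_1$ be an area-preserving homeomorphism, and let $U$ be the largest open set, possibly empty, on which $F\in W^{1,1}_{loc}$. There are smooth $w_k\in\mathcal P_1$ with $|J_{w_k}|\le1+o(1)$ that converge to $F$ uniformly and in $W^{1,1}_{loc}(U)$.

*Proof.* All constructions are periodic, and sums and integrals are taken on the torus. Fix a compact $E\subset U$ and $\varepsilon>0$. By Lemma 8, it suffices to find a Lipschitz $w\in\mathcal P_1$ with
$$|J_w|\le1+\varepsilon,\qquad|w-F|\le\varepsilon,\qquad\int_E|Dw-DF|\le\varepsilon.$$
As in [HP], we divide a grid into good and bad squares. The parameters are chosen in this order: $\Lambda$ large, then $h$, $\delta$ and the mesh $r=1/n$ small.

*The grid.* Take an open set $U'$ with $E\subset U'\Subset U$, and put $G=1_{U'}DF$. Let $\mathcal Q$ be the family of grid squares meeting $E$. For small $r$ they lie in $U'$. For $Q\in\mathcal Q$, let $B_Q$ be the value of $DF$ at its centre, and set
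$$e_Q=\int_Q|DF-B_Q|+r\int_{\partial Q}|DF-B_Q|.$$
The average of $\sum e_Q$ over translations of the grid is at most $5\sup_{|y|\le r}\|G(\cdot+y)-G\|_{L^1}$. So we can choose the translations such that $\sum e_Q\to0$ as $r\to0$. We can also require that $\det B_Q=1$, and that $F$ is absolutely continuous on $\partial Q$ with tangential derivative given by $DF$, for all $Q\in\mathcal Q$.

Call $Q\in\mathcal Q$ *good* if $|B_Q|\le\Lambda$ and $e_Q\le\delta r^2$, and *bad* otherwise. Since $r^2|B_Q|\le e_Q+\int_Q|DF|$, the bad squares have total area at most $\|G\|_{L^1}/\Lambda+o(1)$ as $r\to0$.

*The edges.* There is an injective piecewise linear map $\gamma$ on the whole grid with these properties: it equals $F$ at the vertices, it has constant speed on each edge $e$, and $\gamma(e)$ is no longer than $F(e)$ and lies in an arbitrarily small neighbourhood of $F(e)$.

To construct it, centre tiny disjoint discs at the images of the vertices. Inscribe polygonal paths in the arcs $F(e)$, so fine that each meets only its two end discs and different paths meet only inside the open discs. Erase loops. From each path keep a subarc that joins its two discs and otherwise avoids them, and complete it by two radii. None of these operations increases length.

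Let $Q^+$ be an open square slightly larger than $Q$. We may assume $\gamma(\partial Q)\subset F(Q^+)$. As $F(Q^+)$ is simply connected, it contains the polygon bounded by $\gamma(\partial Q)$. That polygon therefore has area less than $(1+\varepsilon)|Q|$.

*Squares that are bad or not in $\mathcal Q$.* After scaling the target, Lemma 7 extends $\gamma$ to $Q$ with $|J_w|\le1+\varepsilon$. On a bad square,
$$\int_Q|Dw|\le Cr\int_{\partial Q}|DF|\le C\Big(e_Q+\int_Q|DF|\Big).$$
So the bad squares contribute at most $\varepsilon/2$ to $\int|Dw-DF|$ when $\Lambda$ is large and $r$ is small.

*Good squares.* On an edge with unit direction $\tau$, the speed of $\gamma$ is at most $|B_Q\tau|+\delta$, and its mean derivative is within $\delta$ of $B_Q\tau$. Expanding the square shows that the mean of $|\gamma'-B_Q\tau|^2$ is at most $5\Lambda\delta$. Hence $|\gamma-\ell|\le C\sqrt{\Lambda\delta}\,r$ on $\partial Q$, for some affine map $\ell$ with linear part $B_Q$.

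Put the origin at the centre of $Q$. On $(1-h)Q$ set $w(x)=\ell(x/(1-h))$, so that $J_w=(1-h)^{-2}\le1+\varepsilon$. For $y\in\partial Q$, interpolate linearly from $\ell(y)$ to $\gamma(y)$ along the segment from $(1-h)y$ to $y$.

In this collar the tangential derivative is at most $C\Lambda$ and the radial derivative is at most $C\sqrt{\Lambda\delta}/h$. For small $\delta$ we get $|J_w|\le1$ and $|Dw|\le C\Lambda$ there. So the good squares contribute at most $C\Lambda h+\sum e_Q\le\varepsilon/2$.

Finally, $w\to F$ uniformly as $r\to0$, because $F$ is uniformly continuous. ∎

## 5. Proof of Theorem 3

Take $w_k$ from Proposition 9. Choose $\kappa_k<1$ with $\kappa_k\to1$ such that $\kappa_kw_k$ has $|J|<1$. Let $u_k$ be the solution of (1) starting from $\kappa_kw_k$.

The initial maps have a common modulus of continuity and a common constant $M$. By Lemmas 4 and 5, a subsequence converges smoothly on compact subsets of $\mathbb R^2\times(0,1)$ to a solution $F_t\in\mathcal P_1$ with $|J|\le1$. By (3) with $\ell$ constant, $|F_t-F|\le\delta+C_\delta t$ for every $\delta>0$. So $F_t\to F$ uniformly.

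Since $F_t-\mathrm{id}$ is periodic, $\int_{[0,1]^2}J_{F_t}=1$. **Hence $J_{F_t}\equiv1$.** A proper local diffeomorphism of $\mathbb R^2$ is a diffeomorphism, so each $F_t$ is an area-preserving diffeomorphism.

Write $\Psi(B)=\sqrt{2+|B|^2}$. Let $\overline B_R(x_0)\subset U$, and let $\phi_t$ be the positive part of the function $\phi(\cdot,t)$ of Lemma 6. The initial Jacobians are bounded and tend to $1$ in measure on this ball. So the initial area elements converge to $\Psi(DF)$ in $L^1(B_R(x_0))$. Lemma 6 then gives
$$\int\Phi\big(\phi_t\Psi(DF_t)\big)\le\int\Phi\big(\phi_0\Psi(DF)\big), \tag{7}$$
first for Lipschitz $\Phi$, and then for every $\Phi$ in that lemma by monotone convergence.

*Proof of 1.* Suppose $F\in W^{1,p}(B_R(x_0))$. Taking $\Phi(s)=(s_+^p-K)_+$ with $K$ large shows that the functions $(\phi_t\Psi(DF_t))^p$ are uniformly integrable. Together with the uniform convergence of $F_t$, this gives $\phi_tDF_t\rightharpoonup\phi_0DF$ weakly in $L^1(B_R(x_0))$.

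Since $D\Psi$ is bounded, this weak convergence and (7) with $\Phi(s)=s_+$ give
$$\limsup_{t\to0}\int\phi_t\Big[\Psi(DF_t)-\Psi(DF)-D\Psi(DF)\cdot(DF_t-DF)\Big]\le0.$$
By strict convexity of $\Psi$, $DF_t\to DF$ in measure on $B_{R/2}(x_0)$. Vitali's theorem gives convergence in $L^p$ there.

*Proof of 2.* If $\det B=1$, then $\|B^{-1}\|=\|B\|\ge1$ and $\Psi(B)=\|B\|+\|B\|^{-1}$. Apply (7) with $\Phi(s)=(s-L-L^{-1})_+$ and let $R\to\infty$.

*Proof of 3.* Apply (7) with $\Phi(s)=(s-2)_+$ on balls in $V$. This bounds $DF_t$ locally in $V$ for small $t$. Lemma 5 then gives $|D^2F_t|\le Ct^{-1/2}$ locally in $V$. By (3) with $\ell=\mathrm{id}$ and $\delta=0$, we have $|F_t-\mathrm{id}|\le Ct$ locally in $V$. Interpolation gives $|DF_t-I|\le Ct^{1/4}$. ∎

## 6. Proof of Theorem 1

The claims about inverses follow from the other claims. Indeed, the inverses converge locally uniformly (uniformly in (c)) and preserve measure, and
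$$Df_k^{-1}=(\operatorname{adj}Df_k)\circ f_k^{-1}.$$
In the plane $\operatorname{adj}$ is linear. Approximating $Df$ in $L^p$ by continuous functions shows that the right side converges in $L^p$ on the relevant sets.

**Part (a).** The set $\overline V$ meets finitely many components of $\Omega$, and these can be treated separately. So assume $\Omega$ is connected. Choose a compact connected region $K\subset\Omega$ containing $\overline V$ in its interior and bounded by disjoint simple polygons $\Gamma_0,\dots,\Gamma_m$, with $\Gamma_0$ outermost. The curves $f(\Gamma_i)$ have measure zero.

We first correct the areas of the holes. Choose a Möbius map $G$, with pole outside $f(K)$, such that $Gf(\Gamma_0)$ is the outer boundary of $Gf(K)$. Choose a smooth $\sigma>0$ on $\mathbb R^2$ that equals $J_{G^{-1}}$ near $Gf(K)$ and equals $1$ near infinity. For $i\ge1$, arrange that its integral inside $Gf(\Gamma_i)$ is the area inside $\Gamma_i$. Let $T$ be $G$ followed by
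$$y\mapsto\Big(\int_0^{y_1}\sigma(s,y_2)\,ds,\ y_2\Big).$$
Then $J_T=1$ near $f(K)$, and corresponding holes of $K$ and $Tf(K)$ have equal areas.

By the Schoenflies theorem, $T\circ f|_K$ extends to a homeomorphism $H$ of a large square that fixes its boundary. Let $D$ be the closure of a component of the complement of $K$ in this square. On $D$, Lebesgue measure and the measure $E\mapsto|H(E)|$ have equal mass. Both are nonatomic, positive on open sets, and zero on $\partial D$.

By the Oxtoby–Ulam theorem [OU], two such measures on a disc or annulus differ by a homeomorphism fixing the boundary. Precomposing $H$ with these homeomorphisms gives an area-preserving extension $F$ of $T\circ f|_K$.

Extend $F$ periodically and apply Theorem 3 after scaling. As $t\to0$, the maps $T^{-1}\circ F_t$ prove (a).

**Shrinking a Lipschitz domain.** For (b) and (c) we need smooth diffeomorphisms $\varphi_s$ of $\mathbb R^2$, tending to the identity in $C^1$ as $s\downarrow0$, such that
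$$\varphi_s(\overline\Omega)\subset\Omega,\qquad J_{\varphi_s}=e^{-cs}\ \text{ on }\overline\Omega, \tag{8}$$
for some constant $c$.

By [G, Lemma 1.5.1.9], there is a smooth compactly supported field $Z_0$ with $Z_0\cdot\nu\le-1$ a.e. on $\partial\Omega$, where $\nu$ is the outer normal. Choose $c$ so that $h=-c-\operatorname{div}Z_0$ has mean zero on $\Omega$. On $\overline\Omega$ write $h=h_1+h_2$. Here $h_1\in C_c^\infty(\Omega)$ has mean zero, and $h_2$ is smooth, supported in a fixed ball, and arbitrarily small in $L^4$.

Then $h_1=\operatorname{div}Z_1$ for some $Z_1\in C_c^\infty(\Omega,\mathbb R^2)$. The field $Z_2=\frac{x}{2\pi|x|^2}*h_2$ is smooth, uniformly small, and has divergence $h_2$. So $Z=Z_0+Z_1+Z_2$, cut off far from $\Omega$, has divergence $-c$ on $\overline\Omega$ and satisfies $Z\cdot\nu\le-\frac12$. Near each boundary point, $Z$ therefore lies in an open cone of directions along which $1_\Omega$ is nondecreasing. Its flow satisfies (8).

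**Part (b).** The maps $e^{cs/2}f\circ\varphi_s$ converge to $f$ in $W^{1,p}(\Omega)$ as $s\to0$. For fixed $s$, apply (a) on a neighbourhood of $\varphi_s(\overline\Omega)$ to obtain $g_k\to f$. The maps $e^{cs/2}g_k\circ\varphi_s$ are smooth incompressible embeddings of $\overline\Omega$. A diagonal sequence proves (b).

**Part (c).** Composing with $f_0^{-1}$, we may assume $f_0=\mathrm{id}$. Extend $f$ by the identity. The maps $\varphi_s\circ f\circ\varphi_s^{-1}$ are area-preserving and converge to $f$ uniformly and in $W^{1,p}$. So we may assume that $f=\mathrm{id}$ outside a compact set $K\subset\Omega$.

Extend $f$ periodically from a large square, and let $F_t=(y_1,y_2)$ be the flow of Theorem 3. Choose a smooth compact region $D\subset\Omega$ with $K\subset\operatorname{int}D$, and a thin collar $N\Subset\Omega\setminus K$ of $\partial D$. Then $F_t\to\mathrm{id}$ in $C^1$ near $\overline N$.

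Since $J_{F_t}=1$, the form
$$(x_2-y_2)\,dx_1+(y_1-x_1)\,dy_2$$
is closed on $\mathbb R^2$, so it equals $dS$ for some function $S$. For small $t$, $(x_1,y_2)$ are coordinates near $\overline N$. In these coordinates $F_t$ is given by
$$x_2=y_2+\partial_1S,\qquad y_1=x_1+\partial_2S.$$
After subtracting a constant on each component of $N$, we have $S\to0$ in $C^2$ as a function of these coordinates.

Replace $S$ by $\chi S$, where the fixed cutoff $\chi$ is $1$ near the inner side of $N$ and $0$ near the outer side. The same equations then define a map with Jacobian one that is $C^1$-close to the identity and joins $F_t$ to the identity across $N$.

The glued map is a proper local diffeomorphism of $\mathbb R^2$, hence a diffeomorphism. It is the identity outside a compact subset of $\Omega$, and it converges to $f$ uniformly and in $W^{1,p}$ as $t\to0$. ∎

## 7. Proof of Theorem 2

Suppose that smooth incompressible embeddings $f_k$ converge to $f$ in $W^{1,1}(V)$. Along a subsequence they converge in $W^{1,1}(\partial Q)$ for almost every coordinate rectangle $Q\Subset V$. By Green's formula for rectifiable Jordan curves,
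$$|Q|=\oint_{\partial Q}f_k^1\,df_k^2\longrightarrow\oint_{\partial Q}f^1\,df^2=|f(Q)|.$$
So $f$ preserves measure on $V$, and (N) follows.

For the example we use Ponomarev's Cantor construction (see [HK]) with incompressible pieces. Let $r_k=4^{-k}$ and $R_k=(r_k^2+4^{-k})^{1/2}$ for $k\ge0$. Generation $k$ consists of $4^k$ squares, of half-side $r_k$ in the source and $R_k$ in the target. To obtain generation $k+1$, quarter each square and place one new square concentrically in each quarter.

Map each resulting source frame to the corresponding target frame, in coordinates centred at the two frames, by
$$x\mapsto\big(|x|_\infty^2+4^{-k-1}\big)^{1/2}\frac{x}{|x|_\infty},\qquad r_{k+1}\le|x|_\infty\le r_k/2.$$
These maps have Jacobian one and agree on common boundaries. Let $g_k$ be the homeomorphism given by them outside the squares of generation $k$, and by homotheties on those squares. The $g_k$ and their inverses converge uniformly, so the limit $f$ is a homeomorphism.

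The maps $g_k$ and $g_{k+1}$ differ only on a set of area $4^{1-k}$, where their derivatives are $O(2^k)$. Hence $\|Dg_{k+1}-Dg_k\|_{L^p}\le C2^{k(1-2/p)}$, which is summable for $p<2$. Thus $f\in W^{1,p}$ for all $p<2$, and $J_f=1$ a.e. But $f$ maps a square of area $4$ onto a square of area $8$, so (N) fails. ∎

## References

- [AC] B. Andrews, J. Clutterbuck, Time-interior gradient estimates for quasilinear parabolic equations, *Indiana Univ. Math. J.* 58 (2009).
- [CCH] A. Chau, J. Chen, W. He, Lagrangian mean curvature flow for entire Lipschitz graphs, *Calc. Var. PDE* 44 (2012).
- [CCY] A. Chau, J. Chen, Y. Yuan, Lagrangian mean curvature flow for entire Lipschitz graphs II, *Math. Ann.* 357 (2013).
- [CEG] B. Chazelle, H. Edelsbrunner, M. Grigni, L. Guibas, J. Hershberger, M. Sharir, J. Snoeyink, Ray shooting in polygons using geodesic triangulations, *Algorithmica* 12 (1994).
- [CNS] L. Caffarelli, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations I, *Comm. Pure Appl. Math.* 37 (1984).
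- [DP] S. Daneri, A. Pratelli, Smooth approximation of bi-Lipschitz orientation-preserving homeomorphisms, *Ann. Inst. H. Poincaré C* 31 (2014).
- [EH] K. Ecker, G. Huisken, Mean curvature evolution of entire graphs, *Ann. of Math.* 130 (1989).
- [FK] J. Fischer, O. Kneuss, Bi-Sobolev solutions to the prescribed Jacobian inequality in the plane with $L^p$ data, arXiv:1408.1587.
- [G] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
- [H] S. Hencl, Ball–Evans approximation problem: recent progress and open problems, arXiv:2502.01336.
- [HK] S. Hencl, P. Koskela, *Lectures on Mappings of Finite Distortion*, Lecture Notes in Math. 2096, Springer, 2014.
- [HP] S. Hencl, A. Pratelli, Diffeomorphic approximation of $W^{1,1}$ planar Sobolev homeomorphisms, *J. Eur. Math. Soc.* 20 (2018).
- [IKO] T. Iwaniec, L. Kovalev, J. Onninen, Diffeomorphic approximation of Sobolev homeomorphisms, *Arch. Ration. Mech. Anal.* 201 (2011).
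- [KL] H. Koch, T. Lamm, Geometric flows with rough initial data, *Asian J. Math.* 16 (2012).
- [OAI] OpenAI, Strong diffeomorphic approximation in three dimensions (two preprints, for $1\le p\le2$ and $p>2$), github.com/openai/math, September 2026.
- [Oh] Y.-G. Oh, $C^0$-coerciveness of Moser's problem and smoothing area preserving homeomorphisms, preprint, 2006.
- [OU] J. Oxtoby, S. Ulam, Measure-preserving homeomorphisms and metrical transitivity, *Ann. of Math.* 42 (1941).
- [P] A. Pratelli, On the bi-Sobolev planar homeomorphisms and their approximation, *Nonlinear Anal.* 154 (2017).
- [S] J.-C. Sikorav, Approximation of a volume-preserving homeomorphism by a volume-preserving diffeomorphism, preprint, 2007.
- [STW] K. Smoczyk, M.-P. Tsui, M.-T. Wang, Curvature decay estimates of graphical mean curvature flow in higher codimensions, arXiv:1401.4154.
- [TW] M.-P. Tsui, M.-T. Wang, Mean curvature flows and isotopy of maps between spheres, *Comm. Pure Appl. Math.* 57 (2004).
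- [Wan] J. Wan, Sharp interior gradient estimate for area decreasing graphical mean curvature flow in arbitrary codimension, arXiv:2407.05602.
- [W1] M.-T. Wang, Deforming area preserving diffeomorphism of surfaces by mean curvature flow, *Math. Res. Lett.* 8 (2001).
- [W2] M.-T. Wang, Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension, *Invent. Math.* 148 (2002).
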